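# A contractible, locally contractible compactum without the fixed point property

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a compact metric space that is contractible, has a base of contractible open sets, and admits a homeomorphism of period six without fixed points. Thus contractibility and local contractibility together do not imply the fixed point property. A finite group can act on such a space without a common fixed point if and only if its order is not a prime power. A compact metrizable abelian group can act freely on such a space if and only if it is torsion-free and totally disconnected. In particular the $p$-adic integers can, and this disproves the Borsuk–Ulam conjecture of Baum, Dąbrowski and Hajac for compact groups. The construction starts from equivariant maps of spheres with prescribed Lefschetz numbers.

## 1. Introduction.

Let $X$ be a *compactum*, that is, a compact metrizable space. It has the *fixed point property* if every map $X\to X$ has a fixed point. It is *locally contractible* if each neighborhood $U$ of each point contains a neighborhood of that point whose inclusion into $U$ is null-homotopic.

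The Lefschetz fixed point theorem holds for compact absolute neighborhood retracts (ANRs) [9]. Every ANR is locally contractible, and the converse is true for compacta of finite dimension [6]. So a finite-dimensional compactum that is contractible and locally contractible has the fixed point property. This argument breaks down in infinite dimensions, where Borsuk [5] found a locally contractible compactum that is not an ANR.

Weaker hypotheses have long been known to be insufficient. In 1935, Borsuk [4] gave an acyclic, locally connected continuum without the fixed point property. In 1953, Kinoshita [16] gave a contractible one, and Knill [17] later gave further examples; see the survey [3]. Borsuk's continuum is not contractible and Kinoshita's is not locally connected. There remains an old question of the theory of retracts: *does every contractible, locally contractible compactum have the fixed point property?* The closest positive result is due to Cauty [10]. He extended the Lefschetz theorem to locally equiconnected compacta, in which the local contractions can be chosen to depend continuously on their centers.

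The answer to the question is no, even for a stronger form of local contractibility. Let $\mathcal K$ be the class of contractible compacta that have a base of open sets each of which is contractible in itself.

**Theorem 1.1.** *There are a space $X\in\mathcal K$ and a homeomorphism $h\colon X\to X$ of period six that has no fixed point.*

Six is the least possible period, as the following characterization shows. We count $1$ as a prime power.

**Theorem 1.2.** *For a finite group $G$, the following are equivalent.*

1. *The order of $G$ is not a prime power.*
2. *$G$ acts on some space in $\mathcal K$ without a common fixed point.*
3. *Every compactum, including the empty one, is homeomorphic to the fixed point set of an action of $G$ on some space in $\mathcal K$.*

Conner and Floyd [12] constructed periodic maps without fixed points from equivariant selfmaps of spheres of degree zero; see also [8, Chapter I]. The infinite mapping telescope of such a selfmap is contractible but not compact. Its inverse limit is compact and acyclic, but this construction provides neither a contraction nor local contractions. Theorem 1.2 obtains all of these properties in one space.

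The Lefschetz–Hopf theorem expresses the Lefschetz number of a selfmap of a polyhedron as a sum of fixed point indices. On locally contractible compacta, any terms of that sum can be deleted.

**Theorem 1.3.** *Let $f$ be a selfmap of a finite polyhedron $P$, and let $A\subseteq P$ be a closed set, possibly empty, whose frontier contains no fixed point of $f$. Then there are a compactum $Y$ with a base of contractible open sets, a homotopy equivalence $\pi\colon Y\to P$ that is a homeomorphism over $A$, and a map $\hat f\colon Y\to Y$ such that*
$$\pi\hat f=f\pi,\qquad \operatorname{Fix}\hat f=\pi^{-1}(A\cap\operatorname{Fix}f).$$
*In particular, given integers $m_1,\dots,m_k$, some selfmap of a space in $\mathcal K$ has exactly $k$ fixed points, each with a Euclidean neighborhood, and their indices are $m_1,\dots,m_k$.*

The construction also produces free actions.

**Theorem 1.4.** *A compact metrizable abelian group acts continuously and freely on some space in $\mathcal K$ if and only if it is torsion-free and totally disconnected.*

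The group $\mathbb Z_p$ of $p$-adic integers is an example. Averaging a metric over this group, we obtain an isometry of a space in $\mathcal K$ that has no periodic points at all.

Baum, Dąbrowski and Hajac [2] conjectured the following generalization of the Borsuk–Ulam theorem. If a nontrivial compact group $G$ acts freely on a compact Hausdorff space $X$, then there is no equivariant map from the join $X*G$ to $X$. This is known when $G$ has torsion and when the action is locally trivial; see Chirvasitu, Dąbrowski and Tobolski [11], who also show that the conjecture implies a weak form of the Hilbert–Smith conjecture.

**Corollary 1.5.** *The Baum–Dąbrowski–Hajac conjecture is false for $G=\mathbb Z_p$, for every prime $p$.*

Our fixed-point-free examples are necessarily infinite-dimensional, so they say nothing about actions on manifolds.

Arkowitz and Brown [1] characterized the Lefschetz number. Their axioms reduce it to a sum of degrees, one for each sphere in a wedge. In Section 2 such a sum also appears: we attach whole orbits of spheres and choose their degrees so that an equivariant map acquires Lefschetz number one. The maps obtained in this way are of a classical kind. The new step is in Section 3, which converts any sequence of them into a space in $\mathcal K$. The theorems are deduced in Sections 4 and 5.

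## 2. Lefschetz numbers and equivariant maps.

Write $L$ for the Lefschetz number and put $\widetilde L=L-1$. Arkowitz and Brown [1] show that $\widetilde L$ is determined by homotopy invariance, additivity on cofiber sequences, and the two rules
$$\widetilde L(\beta\alpha)=\widetilde L(\alpha\beta),\qquad \widetilde L(\phi)=(-1)^d\sum_\Sigma\deg\phi_\Sigma. \tag{2.1}$$
In the second rule, $\phi$ is a selfmap of a finite wedge of $d$-spheres $\Sigma$, and $\phi_\Sigma$ is the restriction of $\phi$ to $\Sigma$ followed by the projection onto $\Sigma$. This rule also holds for a $d$-sphere with further $d$-spheres attached at distinct points, because collapsing an arc through those points is a homotopy equivalence onto a wedge.

If a finite group permutes the spheres and commutes with $\phi$, then the spheres of one orbit contribute equal degrees. So the Lefschetz number should be adjustable in steps equal to the sizes of the orbits. The next lemma makes this precise. It is a case of the equivariant Hopf theorem [13, Chapter II], and the construction goes back to [12].

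Let $S$ be the unit sphere of $\mathbb C^n$, where $n\ge2$. Since $S$ has odd dimension, $L(g)=1-\deg g$ for every selfmap $g$. By Hopf's theorem, $g$ is null-homotopic if and only if $L(g)=1$. Given actions $\rho,\rho'$ of a group $G$ on $S$, we call $g$ *equivariant from $\rho$ to $\rho'$* if $g\rho(\gamma)=\rho'(\gamma)g$ for all $\gamma\in G$.

**Lemma 2.1.** *Let $\rho,\rho'$ be unitary actions of a finite group $G$ on $S$, and let $f\colon S\to S$ be equivariant from $\rho$ to $\rho'$. Let $v_1,\dots,v_r$ lie in distinct $\rho$-orbits and have stabilizers $H_1,\dots,H_r$. Suppose that there are unitary maps $U_i$ with*
$$U_iv_i=f(v_i),\qquad U_i\rho(\eta)=\rho'(\eta)U_i\quad(\eta\in H_i).$$
*Then, for any integers $k_1,\dots,k_r$, there is a map $g\colon S\to S$, equivariant from $\rho$ to $\rho'$, such that*
$$L(g)=L(f)-\sum_i k_i\,[G:H_i].$$

*Proof.* For a point $v=\rho(\gamma)v_i$ of one of the given orbits, set $k_v=k_i$ and $U_v=\rho'(\gamma)U_i\rho(\gamma)^{-1}$. By hypothesis, $U_v$ does not depend on the choice of $\gamma$, and $U_vv=f(v)$. Form a space $W$ by attaching to $S$, at each such $v$, a copy $S_v$ of $S$ by its own point $v$. The action $\rho$ extends to $W$ and permutes these copies.

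Choose $\epsilon>0$ so small that the closed geodesic balls of radius $2\epsilon$ about the points $v$ are embedded and disjoint. Let $\alpha\colon S\to W$ be the identity outside these balls. For a unit tangent vector $\xi$ at $v$, put
$$\alpha(\exp_v(\ell\xi))=\begin{cases}-\exp_v(\pi \ell\xi/\epsilon)\in S_v,&0\le \ell\le\epsilon,\\ \exp_v((2\ell-2\epsilon)\xi)\in S,&\epsilon\le \ell\le2\epsilon.\end{cases}$$
Both formulas give the attaching point when $\ell=\epsilon$. The map $\alpha$ commutes with $\rho$. Its composite with the projection onto any one sphere of $W$ has degree one, since the antipodal map of $S$ preserves orientation.

Define $\beta\colon W\to S$ to be $f$ on $S$. On $S_v$, put
$$\beta(ae^{i\theta}v+w)=U_v(ae^{ik_v\theta}v+w),\qquad a\ge0,\quad w\perp\mathbb Cv.$$
This map of $S_v$ has degree $k_v$ and sends $v$ to $f(v)$. Thus $\beta$ is continuous, and it is equivariant from $\rho$ to $\rho'$ by the definition of $U_v$.

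Let $g=\beta\alpha$. The selfmap $\alpha\beta$ of $W$ has $\deg(\alpha\beta)_S=\deg f$ and $\deg(\alpha\beta)_{S_v}=k_v$. By (2.1),
$$\widetilde L(g)=\widetilde L(\alpha\beta)=-\deg f-\sum_vk_v=\widetilde L(f)-\sum_ik_i[G:H_i].\qquad\square$$

We need two situations in which the value $L(g)=1$ can be reached.

**Corollary 2.2.** *If the order of a finite group $G$ is not a prime power, then $G$ has an effective unitary action on a sphere $S$ of dimension at least three, with no common fixed point, that commutes with a null-homotopic map $g\colon S\to S$.*

*Proof.* Let $G$ act by left translation on the space of functions $G\to\mathbb C$ with sum zero, and let $S$ be its unit sphere. The action is effective and has no common fixed point, and $\dim S=2|G|-3\ge9$.

Choose one Sylow subgroup $H_i$ for each prime dividing $|G|$. These subgroups are proper. Subtract from the characteristic function of $H_i$ its mean value, and normalize. This gives a point $v_i\in S$ with stabilizer $H_i$. The stabilizers have different orders, so the orbits are distinct.

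The indices $[G:H_i]$ have greatest common divisor one, so $\sum k_i[G:H_i]=-1$ for suitable integers $k_i$. Apply Lemma 2.1 with $\rho'=\rho$, taking $f$ and all the $U_i$ to be the identity. Since $L(f)=0$, we get $L(g)=1$. $\square$

Let $\widehat{\mathbb Z}=\varprojlim\mathbb Z/n=\prod_p\mathbb Z_p$. Define $n_0=2$ and $n_{j+1}=(j+1)n_j^2$, so that $j!$ divides $n_j$. Let $\rho_j$ be the action of $\widehat{\mathbb Z}$ on $S^3\subset\mathbb C^2$, through its quotient $\mathbb Z/n_j$, in which $1$ acts as multiplication by $e^{2\pi i/n_j}$.

**Corollary 2.3.** *For each $j\ge0$ there is a null-homotopic map $g_j\colon S^3\to S^3$ that is equivariant from $\rho_{j+1}$ to $\rho_j$.*

*Proof.* Put $q=n_{j+1}/n_j=(j+1)n_j$. The map
$$f(z,w)=\frac{(z^q,w^q)}{\|(z^q,w^q)\|}$$
is equivariant from $\rho_{j+1}$ to $\rho_j$ and has degree $q^2=(j+1)n_{j+1}$. The group $\mathbb Z/n_{j+1}$ acts freely by $\rho_{j+1}$. So Lemma 2.1 applies to any one point $v_1$ and any unitary map taking $v_1$ to $f(v_1)$. With $k_1=-(j+1)$, it gives $L(g_j)=1-q^2+(j+1)n_{j+1}=1$. $\square$

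The inverse limit of the maps $g_j$ is a compactum of trivial shape with a free action of $\widehat{\mathbb Z}$. We claim no novelty for this. To our recollection, free $p$-adic actions on such compacta occur in unpublished work of Bestvina and Edwards; see [14].

## 3. Construction of the compacta.

In this section $S$ is the unit sphere of a real Euclidean space of dimension at least four, and $o\in S$ is a base point. We prove the following result.

**Theorem 3.1.** *Let $\rho_0,\rho_1,\dots$ be continuous orthogonal actions of a topological group $G$ on $S$. Suppose that for each $j\ge0$ there is a null-homotopic map $g_j\colon S\to S$ that is equivariant from $\rho_{j+1}$ to $\rho_j$. Then $G$ acts continuously on a space $X\in\mathcal K$ that maps equivariantly onto $(S,\rho_j)$ for every $j$.*

The space $X$ will be a compact substitute for the homotopy inverse limit [7] of the maps $g_j$. In place of paths we use finite chains of points, as Milnor did in [18], but we fix the number of points at each level.

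Write $p\sim q$ if $\langle p,q\rangle\ge0$, and let $D(q)=\{p\in S:p\sim q\}$ be the closed hemisphere centered at $q$.

Consider first a single null-homotopic map $g\colon S\to S$. A null-homotopy is uniformly continuous, so there are maps $\phi_0,\dots,\phi_m\colon S\to S$, with $m\ge1$, such that for all $y\in S$
$$\phi_0(y)=o,\qquad \phi_m(y)=g(y),\qquad \phi_i(y)\sim\phi_{i+1}(y)\quad(0\le i<m).$$
Put $N=m+2$. A *link* for $g$ is a tuple $c=(x_0,\dots,x_N;y)$ of points of $S$ such that
$$x_0\sim x_1\sim\cdots\sim x_N=g(y).$$
The links form a compactum $C$. Define $s,t\colon C\to S$ by $s(c)=x_0$ and $t(c)=y$.

**Lemma 3.2.** *There are a compact convex subset $F$ of a Euclidean space and a homeomorphism $C\cong F\times S$ under which $t$ is the projection onto $S$.*

*Proof.* For $p\sim q$, let $R(p,q)$ be the rotation that takes $p$ to $q$ and fixes every vector orthogonal to both. It depends continuously on $(p,q)$, as the formula
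$$R(p,q)x=x-\frac{\langle p+q,x\rangle}{1+\langle p,q\rangle}(p+q)+2\langle p,x\rangle q$$
shows. The orthogonal map
$$\Lambda(y)=R(\phi_{m-1}(y),\phi_m(y))\cdots R(\phi_0(y),\phi_1(y))$$
depends continuously on $y$ and takes $o$ to $g(y)$.

Given a link, put $\Lambda_N=\Lambda(y)$. For $i=N-1,\dots,0$, put
$$u_i=\Lambda_{i+1}^{-1}x_i,\qquad \Lambda_i=R(x_{i+1},x_i)\Lambda_{i+1}.$$
Then $\Lambda_io=x_i$ for every $i$, so the condition $x_i\sim x_{i+1}$ says exactly that $u_i\in D(o)$. Conversely, any $y\in S$ and $u_0,\dots,u_{N-1}\in D(o)$ determine a unique link, by the same recursion with $x_i=\Lambda_{i+1}u_i$. Both constructions are continuous. Identify $D(o)$ with a closed ball and take $F=D(o)^N$. $\square$

From now on we also write links as pairs $(u,y)\in F\times S$.

**Lemma 3.3.** *Let $a\in S$.*

1. *There is a map $\sigma_a\colon S\to F$ such that $s(\sigma_a(y),y)=a$ for all $y\in S$.*
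2. *For each $y\in S$, the set $\{u\in F:s(u,y)=a\}$ is path connected.*

*Proof.* For (1), choose $a'\in S$ orthogonal to $a$ and $o$. Let $\sigma_a(y)$ be the $F$-coordinate of the link
$$(a,a',\phi_0(y),\dots,\phi_m(y);y).$$

For (2), we first note that $D(p)\cap D(q)$ is path connected for all $p,q\in S$. Choose $w\in S$ orthogonal to $p$ and $q$. Any point of $D(p)\cap D(q)$ other than $-w$ is joined to $w$ within that set by the shorter great circle arc. The point $-w$ is joined to $w$ through a unit vector orthogonal to $p$, $q$ and $w$. Consequently an entry $x_i$ of a link, with $0<i<N$, can be moved continuously to any point of $D(x_{i-1})\cap D(x_{i+1})$ while the other entries stay fixed.

Now take a link with $s=a$ and $t=y$, and put $b=g(y)$. Suppose that $x_k=\cdots=x_N=b$ for some $k\ge3$, as is the case for $k=N$. Move $x_{k-2}$ to a unit vector orthogonal to $x_{k-3}$, $x_{k-1}$ and $b$. Such a vector exists because the ambient dimension is at least four. We may then move $x_{k-1}$ to $b$, which lowers $k$ by one.

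Repeating this step, we reach a link $(a,x_1,b,\dots,b;y)$. Any two links of this form are joined by moving $x_1$. $\square$

The next lemma is the source of local contractibility. It says that, starting from any link, we can move the end $t$ over the whole sphere while the end $s$ hardly moves.

**Lemma 3.4.** *Let $(u,y)\in F\times S$, and let $B$ be an open neighborhood of $s(u,y)$ in $S$. Then there is a map $\sigma\colon S\to F$ such that $\sigma(y)=u$ and $s(\sigma(z),z)\in B$ for all $z\in S$.*

*Proof.* Put $a=s(u,y)$. By Lemma 3.3 there is a path $\omega\colon[0,1]\to F$ from $u$ to $\sigma_a(y)$ with $s(\omega(\tau),y)=a$ for all $\tau$. For $\epsilon>0$, write $\ell=\|z-y\|/\epsilon$ and define
$$\sigma(z)=\begin{cases}\omega(\ell),&\ell\le1,\\ (2-\ell)\,\sigma_a(y)+(\ell-1)\,\sigma_a(z),&1\le\ell\le2,\\ \sigma_a(z),&\ell\ge2.\end{cases}$$
This is a continuous map into the convex set $F$, and $\sigma(y)=u$.

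If $\ell\ge2$, then $s(\sigma(z),z)=a$. If $\ell\le2$, then the distance from $(\sigma(z),z)$ to the compact set $\omega([0,1])\times\{y\}$ tends to zero with $\epsilon$, uniformly in $z$. That compact set lies in the open set $s^{-1}(B)$. So $\sigma$ has the required property when $\epsilon$ is small. $\square$

We now return to the sequence of maps $g_j$. Let $C_j\cong F_j\times S$ be the space of links for $g_j$; the length $N$ may depend on $j$. For $n\ge0$, define the compactum
$$X_n=\Big\{(c_n,c_{n+1},\dots)\in\prod_{j\ge n}C_j\ :\ t(c_j)=s(c_{j+1})\text{ for all }j\ge n\Big\},$$
and define $e\colon X_n\to S$ by $e(c_n,c_{n+1},\dots)=s(c_n)$. By Lemma 3.2, there is a homeomorphism
$$F_n\times X_{n+1}\longrightarrow X_n,\qquad (u,z)\longmapsto\big((u,e(z)),\,z\big). \tag{3.1}$$

**Lemma 3.5.** *Each $X_n$ is nonempty and contractible.*

*Proof.* After reindexing we may assume that $n=0$. By Lemma 3.3, choose maps $\sigma^j\colon S\to F_j$ with $s(\sigma^j(y),y)=o$ for all $y$. Both ends of the link $c_j^*=(\sigma^j(o),o)$ equal $o$. Hence $x^*=(c_0^*,c_1^*,\dots)$ belongs to $X_0$.

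Let $T_j\colon X_j\to X_{j+1}$ delete the first link. In the coordinates (3.1), define $r_j\colon X_{j+1}\to X_j$ by $r_j(z)=(\sigma^j(e(z)),z)$. Linear interpolation in $F_j$ gives a homotopy $h^j_\tau$ from the identity of $X_j$ to $r_jT_j$. Consider the homotopies
$$K^j_\tau=r_0\cdots r_{j-1}\,h^j_\tau\,T_{j-1}\cdots T_0\colon X_0\to X_0\qquad(j\ge0).$$
Then $K^0_0$ is the identity and $K^j_1=K^{j+1}_0$. Run $K^j$ during the time interval $[1-2^{-j},\,1-2^{-j-1}]$, and send all of $X_0$ to $x^*$ at time $1$.

It remains to check continuity at time $1$. Each composite $er_i$ is constant with value $o$. Therefore, for $i\le j-2$, every point in the image of $r_0\cdots r_{j-1}$ has $C_i$-coordinate $c_i^*$. So the $C_i$-coordinate of our homotopy is constantly $c_i^*$ from time $1-2^{-i-2}$ on. All coordinates are thus continuous, and we have a contraction. $\square$

**Lemma 3.6.** *The space $X_0$ has a base of contractible open sets.*

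*Proof.* Let $U$ be a neighborhood of $x=(c_0,c_1,\dots)$, and write $c_j=(u_j,y_j)$. We may assume that $U$ is defined by open conditions on the first $n$ links, for some $n\ge1$. Iterating (3.1) gives a homeomorphism
$$\Theta\colon F_0\times\cdots\times F_{n-1}\times X_n\longrightarrow X_0.$$
The first $n$ links of $\Theta(w,z)$ are a continuous function of the pair $(w,e(z))$. Hence there are a convex, relatively open neighborhood $\Omega$ of $(u_0,\dots,u_{n-1})$ in $F_0\times\cdots\times F_{n-1}$, and an open neighborhood $B$ of $s(c_n)$ in $S$, such that
$$\Theta\big(\Omega\times e^{-1}(B)\big)\subseteq U. \tag{3.2}$$

Lemma 3.4 gives a map $\sigma\colon S\to F_n$ with $\sigma(y_n)=u_n$ and $s(\sigma(y),y)\in B$ for all $y\in S$. By compactness, there is $\delta>0$ such that $s(u,y)\in B$ whenever $u\in F_n$ and $\|u-\sigma(y)\|<\delta$. Using (3.1), define an open subset of $X_n$ by
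$$O=\{(u,z)\in F_n\times X_{n+1}:\|u-\sigma(e(z))\|<\delta\}.$$
It contains $(c_n,c_{n+1},\dots)$ and is contained in $e^{-1}(B)$.

Moving $u$ linearly to $\sigma(e(z))$ is a deformation retraction of $O$ onto the graph of $\sigma e$. This graph is homeomorphic to $X_{n+1}$, so $O$ is contractible by Lemma 3.5. Therefore $\Theta(\Omega\times O)$ is a contractible open neighborhood of $x$. By (3.2), it lies in $U$. $\square$

**Proof of Theorem 3.1.** Put $X=X_0$. By Lemmas 3.5 and 3.6, $X\in\mathcal K$. Let $G$ act on $C_j$, in its original coordinates, by
$$\gamma\cdot(x_0,\dots,x_N;y)=\big(\rho_j(\gamma)x_0,\dots,\rho_j(\gamma)x_N;\ \rho_{j+1}(\gamma)y\big).$$
The right side is a link, because orthogonal maps preserve the relation $\sim$ and $g_j$ is equivariant. These actions preserve the equations $t(c_j)=s(c_{j+1})$, so they define a continuous action on $X$.

The map $x\mapsto s(c_j)$ is equivariant to $(S,\rho_j)$. It is onto, since $X\to X_j$ is onto by (3.1) and $e\colon X_j\to S$ is onto by Lemma 3.3(1). $\square$

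## 4. The fixed point property.

**Proof of Theorem 1.1.** Apply Corollary 2.2 to $G=\mathbb Z/6$, and use the resulting action and map at every level in Theorem 3.1. We obtain $X\in\mathcal K$ and an equivariant surjection $X\to S$. Let $h$ be the homeomorphism of $X$ given by a generator of $G$. It has period six, because the action on $S$ is effective. A fixed point of $h$ would map to a common fixed point of $G$ in $S$, and there is none. $\square$

To prescribe fixed points, we use one further construction. Let $X\in\mathcal K$, and let $K_\tau$ be a contraction of $X$, with $K_0$ the identity and $K_1$ constant at $x^*$. Let $P$ be a compactum with a base of contractible open sets, and let $A\subseteq P$ be closed. Form $Y(P,A)$ from $P\times X$ by collapsing $\{a\}\times X$ to a point, separately for each $a\in A$. Write $\pi\colon Y(P,A)\to P$ for the projection.

**Lemma 4.1.** *The space $Y(P,A)$ is a compactum with a base of contractible open sets. The map $\pi$ is a homotopy equivalence, and it is a homeomorphism over $A$.*

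*Proof.* Embed $X$ in Hilbert space, and choose a map $\lambda\colon P\to[0,1]$ with zero set $A$. Then $(p,x)\mapsto(p,\lambda(p)x)$ identifies $Y(P,A)$ with a compact metric space. Over $A$, the map $\pi$ is a continuous bijection of compacta.

The homotopy $[p,x]\mapsto[p,K_\tau(x)]$ preserves $\pi$ and ends in the section $p\mapsto[p,x^*]$. So $\pi^{-1}(U)\to U$ is a homotopy equivalence for every open set $U\subseteq P$.

Let $a\in A$. Since $\pi$ is closed and $\pi^{-1}(a)$ is a single point, the sets $\pi^{-1}(U)$, with $U$ a contractible open neighborhood of $a$, form a base at that point. All other points lie in the open set $(P-A)\times X$, where products of contractible open sets form a base. $\square$

We also use Smith's theorem in the following form [8, Chapter III, §7]: *a finite $p$-group acting on a compact Hausdorff space with the mod $p$ Čech cohomology of a point has a common fixed point.*

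**Proof of Theorem 1.2.** Taking the empty compactum shows that (3) implies (2). Smith's theorem shows that (2) implies (1).

Assume (1). By Corollary 2.2 and Theorem 3.1, $G$ acts on some $X\in\mathcal K$ without a common fixed point. Embed a given compactum $A$ in the Hilbert cube $Q$. By Lemma 4.1, $Y(Q,A)\in\mathcal K$. The action $\gamma[p,x]=[p,\gamma x]$ has fixed point set $\pi^{-1}(A)$, which is homeomorphic to $A$. $\square$

**Proof of Theorem 1.3.** Take $X$ and $h$ from Theorem 1.1, and let $Y=Y(P,A)$. The set $(\operatorname{Fix}f)-A$ is closed, because $f$ has no fixed point on the frontier of $A$. Choose a map $\psi\colon P\to[0,1]$ that is $0$ on this set and $1$ on $A$. Define
$$\hat f[p,x]=\big[f(p),\,K_{\psi(p)}(h(x))\big].$$
For $p\in A$ the right side does not depend on $x$. Hence $\hat f$ is well defined and continuous, and $\pi\hat f=f\pi$.

A fixed point of $\hat f$ must lie over a fixed point $p$ of $f$. If $p\in A$, the single point over $p$ is fixed. If $p\notin A$, then $\hat f$ acts on the fiber over $p$ as $h$, which has no fixed point. Together with Lemma 4.1, this proves the first assertion.

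For the second, let $P$ be a closed disk in $\mathbb C$. Let $A$ consist of $k$ small disjoint closed disks in its interior, with centers $z_1,\dots,z_k$. On the $j$th disk put
$$f(z_j+re^{i\theta})=z_j+re^{i\theta}-re^{im_j\theta}.$$
If the disks are small enough, this maps $A$ into $P$, and it extends to a selfmap of $P$ by Tietze's theorem. Its only fixed points in $A$ are the $z_j$, and $z_j$ has index $m_j$. The space $Y$ is contractible, and $\pi$ conjugates $\hat f$ to $f$ near these points. $\square$

In [1], the Normalization Property is proved by checking the axioms for the fixed point index. Theorem 1.1 shows that no such index exists on locally contractible compacta. A homotopy invariant index that takes the value one on constant maps would take the value one on $h$, although $h$ has no fixed point.

## 5. Free actions.

We use the structure theorem for torsion-free compact abelian groups [15, Theorem 25.8]. Such a group has the form
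$$\Sigma^{a}\times\prod_p\mathbb Z_p^{\,a_p}, \tag{5.1}$$
where $\Sigma$ is the solenoid dual to the discrete group $\mathbb Q$. The group is totally disconnected exactly when $a=0$. If it is metrizable, the exponents are at most countable.

**Proof of Theorem 1.4.** By Corollary 2.3 and Theorem 3.1, $\widehat{\mathbb Z}$ acts on a space $X\in\mathcal K$ that maps equivariantly to $(S^3,\rho_j)$ for every $j$. Each point of that sphere has stabilizer $n_j\widehat{\mathbb Z}$. So the stabilizer of a point of $X$ lies in $\bigcap_jn_j\widehat{\mathbb Z}$. This intersection is zero, since $j!$ divides $n_j$. Thus the action is free.

The class $\mathcal K$ is closed under countable products, because a product of contractible spaces is contractible. Hence $\widehat{\mathbb Z}^{\mathbb N}$ acts freely on $X^{\mathbb N}\in\mathcal K$. By (5.1), every torsion-free, totally disconnected, compact metrizable abelian group is a closed subgroup of $\widehat{\mathbb Z}^{\mathbb N}$. This proves that the conditions are sufficient.

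Conversely, let a compact abelian group act freely on some $X\in\mathcal K$. By Smith's theorem it is torsion-free. In view of (5.1), it remains to show that $\Sigma$ cannot act freely on $X$. Suppose that it does. There is a closed subgroup $\Gamma\cong\widehat{\mathbb Z}$ of $\Sigma$ whose quotient is a circle, and this circle acts freely on $X/\Gamma$.

Let $q\colon X\to X/\Gamma$ be the quotient map. It is proper and has totally disconnected fibers, so in sheaf cohomology
$$H^*(X;\mathbb Q)=H^*(X/\Gamma;q_*\mathbb Q).$$
Averaging locally constant functions over the profinite group $\Gamma$ splits the inclusion $\mathbb Q\to q_*\mathbb Q$. Therefore $X/\Gamma$ has the rational cohomology of a point.

A free circle action on a compactum is a locally trivial principal bundle [8, Chapter II, §5]. In the Gysin sequence of $X/\Gamma\to X/\Sigma$, multiplication by the Euler class is injective on $H^*(X/\Sigma;\mathbb Q)$, because the total space is acyclic. So no power of the Euler class is zero. But $X/\Sigma$ is covered by finitely many open sets over which the bundle is trivial, and this makes the Euler class nilpotent. The contradiction completes the proof. $\square$

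**Proof of Corollary 1.5.** By Theorem 1.4, $G=\mathbb Z_p$ acts freely on some $X\in\mathcal K$. Let $K_\tau$ contract $X$ to $x^*$. The join $X*G$ is the quotient of $X\times G\times[0,1]$ in which the $G$-coordinate is forgotten at $\tau=0$ and the $X$-coordinate is forgotten at $\tau=1$. It carries the diagonal action. The map
$$(x,\gamma,\tau)\longmapsto\gamma\,K_\tau(\gamma^{-1}x)$$
is continuous and equivariant. It equals $x$ at $\tau=0$ and $\gamma x^*$ at $\tau=1$. It therefore induces an equivariant map $X*G\to X$. $\square$
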